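# Wave fronts in the discrete spectrum of orthogonal and symplectic groups

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $K$ be a number field and $\mathbb A$ its ring of adeles. The group $G$ is either $Sp(2n)$ or a quasi-split special orthogonal group $SO(V)$ over $K$. Let $N$ be the dimension of the standard representation of its dual group, so that $N=2n+1$ for $Sp(2n)$ and $N=2n$ for $SO(2n+1)$ and $SO(2n)$. By [Ar], the discrete spectrum of $G$ is a sum of subspaces $L^2_\psi$ indexed by parameters
$$\psi=(\tau_1,b_1)\boxplus\dots\boxplus(\tau_r,b_r).$$
Here $\tau_i$ is a self-dual cuspidal representation of $GL(a_i)$ and $\sum a_ib_i=N$, cf. 1.2. Let $p(\psi)$ be the partition of $N$ to which each index $i$ contributes $a_i$ parts equal to $b_i$. The duality of Spaltenstein and Barbasch–Vogan turns it into a partition $d(p(\psi))$, which labels a nilpotent orbit of $G$.

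A nilpotent element of $\mathfrak g(K)$ defines a Fourier coefficient of automorphic forms, cf. 1.3. The type of the coefficient is the Jordan partition of the element. We say that an automorphic representation *has wave front* $\mu$ if it has a non-zero coefficient of type $\mu$, and all its non-zero coefficients have type $\le\mu$.

Over a $p$-adic field of large residual characteristic, Waldspurger proved in [W] that the Aubert duals of the tempered representations of unipotent reduction of $SO(2n+1)$ have the wave front given by $d$. This is a case of the local form of a conjecture that Jiang stated globally ([J], Conjecture 4.2). The global conjecture has two parts:

(a) all non-zero coefficients of the constituents of $L^2_\psi$ have type $\le d(p(\psi))$;

(b) some constituent of $L^2_\psi$ has wave front $d(p(\psi))$.

Part (a) can be checked at a single unramified place. Part (b) asserts that a global period does not vanish, and it is the subject of this article.

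Put $\lambda_k=\sum_{b_i\ge k}a_i$. Call an index $i$ *critical* if $\tau_i$ is of symplectic type and $\lambda_{b_i}\not\equiv N \pmod 2$. The partition $p(\psi)$ is special exactly when no index is critical. In that case the following condition is empty.

(H) For each integer $b$, there are infinitely many quadratic characters $\chi$ such that $L(1/2,\tau_i\otimes\chi)\ne0$ for all the critical $i$ with $b_i=b$.

**Theorem.** *(i) If $p(\psi)$ is special, or more generally if (H) holds, then $L^2_\psi$ contains an irreducible representation with wave front $d(p(\psi))$.*

*(ii) Let $K=\mathbb Q$. For every non-special partition $p$ of the type of the dual group, there is a parameter $\psi$ with $p(\psi)=p$ and $L^2_\psi=0$.*

*(iii) For $K=\mathbb Q$ and $G=SO(7)$, there is a parameter $\psi$ such that $L^2_\psi\neq0$ and no constituent of $L^2_\psi$ has a non-zero coefficient of type $d(p(\psi))$.*

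So, over $\mathbb Q$, Jiang's conjecture holds for all the parameters with a given partition if and only if that partition is special. It remains false if one discards the parameters with $L^2_\psi=0$.

Part (a) was studied by Jiang and Liu, cf. [JL2]. We recall in 3.1 how it follows from [W] and [O], and claim no novelty for it. For the local conjecture, see [AC] and [LS]. When all the $b_i$ equal $1$, part (b) is the automorphic descent of Ginzburg, Rallis and Soudry [GRS]. The other published cases known to us concern particular families of residual representations and their descents, cf. [GJS], [JL1], [GS]. Residues cannot suffice in general, because poles of Eisenstein series disappear when central values $L(1/2,\tau_i\times\tau_j)$ vanish. In the special case, (i) makes no assumption on these values or on the local components of the $\tau_i$.

For orthogonal groups, we iterate the construction of [GRS]. Let $\psi^\pm$ be obtained by replacing every $b_i$ by $b_i\pm1$. From a representation with parameter $\psi^-$, we obtain one with parameter $\psi^+$ by taking residues. A Bessel coefficient then leads down to $\psi$. There are two difficulties.

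The first is to produce the poles. The constant term involves partial $L$-functions at $1/2,0,-1/2,\dots$, where they may vanish, and we know nothing about the ramified local components. We order the inducing data so that the Whittaker coefficient of the linear part of the Levi subgroup has these same factors in its denominator. They then cancel identically (2.8).

The second is that the Bessel coefficients need not be cuspidal. We prove that they are square integrable by comparing two facts. One unramified place bounds their mean exponents strictly by $1/2$. Failure of square integrability would produce a positive mean exponent lying in $\frac12\mathbb Z$.

The case of $Sp(2n)$ is deduced from that of $SO(4n)$.

**Remark.** Like the statement of the conjecture, our proofs rest on the results of [Ar]; see [AGIKMS] for their status. We do not prove that (H) is necessary for each individual parameter, and we do not treat unitary groups.

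## 1. Partitions and Fourier coefficients

### 1.1. Duality

For a partition $q$, let $q_O$ be the largest orthogonal partition $\le q$. The usual algorithm for $q_O$ gives:

(1) if $q_1$ is odd, $q_O=(q_1)\cup(q_2,q_3,\dots)_O$;

(2) if $q_1=q_2$ is even, $q_O=(q_1,q_1)\cup(q_3,\dots)_O$;

(3) if $q_1$ is even and $q_1>q_2$, $q_O=(q_1-1)\cup(q_2+1,q_3,\dots)_O$, and all the parts of $q_O$ are $<q_1$.

Let $p$ be a partition of the type of the dual group, with transpose $(\lambda_1,\lambda_2,\dots)$. By [W] 1.6 and 1.7,
$$d(p)=(\lambda_1+1,\lambda_2,\dots)_O\ \text{ for }SO(2n+1),\qquad d(p)=(\lambda_1,\lambda_2,\dots)_O\ \text{ for }SO(2n).$$
For $Sp(2n)$, one lowers the last non-zero $\lambda_k$ by $1$ and takes the largest symplectic partition below the result.

The partition $p$ is special when its transpose is symplectic ($N$ even) or orthogonal ($N$ odd). Say that $b$ has bad parity if the type of $p$ forces its multiplicity to be even. Then $\lambda_b\equiv\lambda_{b+1} \pmod 2$. Grouping the $\lambda_k$ into these pairs shows that $p$ is special if and only if $\lambda_b\equiv N \pmod 2$ for every part $b$ of bad parity.

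### 1.2. Parameters

A self-dual cuspidal representation $\tau$ is orthogonal or symplectic according as $L(s,\tau,\mathrm{Sym}^2)$ or $L(s,\tau,\wedge^2)$ has a pole at $1$. The pair $(\tau,b)$ has the type of $\tau$ if $b$ is odd, and the other type if $b$ is even.

A parameter of $G$ is a sum of *distinct* pairs $(\tau_i,b_i)$ of the type of the dual group, with $\sum a_ib_i=N$. Let $\omega_i$ be the central character of $\tau_i$. The determinant $\prod\omega_i^{b_i}$ must be the discriminant character of $V$ if $G=SO(V)$ with $\dim V$ even, and trivial otherwise. The transpose of $p(\psi)$ is the sequence $(\lambda_k)$ of the introduction, and $b_i$ has bad parity exactly when $\tau_i$ is symplectic. In forming $\psi^-$ we drop the pairs $(\tau,0)$.

We view Satake parameters in $GL(N)$. Let $\psi_v$ be the Satake parameter at $v$ of the isobaric sum of the $\tau_i|\cdot|^x$, for $x=\frac{1-b_i}2,\dots,\frac{b_i-1}2$. Except in 3.4 and 3.5, we only use two consequences of [Ar], Theorem 1.5.2:

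(1) a discrete automorphic representation has Satake parameters $\psi_v$, at almost all $v$, for a unique parameter $\psi$, and this defines $L^2_\psi$;

(2) the archimedean components of the constituents of $L^2_\psi$ belong to a finite set.

### 1.3. Fourier coefficients

Fix a non-trivial character $\vartheta$ of $K\backslash\mathbb A$, and let $\langle\ ,\ \rangle$ be the trace form on $\mathfrak g$. A *grading* is a semisimple element $S\in\mathfrak g(K)$ with rational eigenvalues. Put $U_S=\exp(\mathfrak g_{S>1})$. If $\xi\in\mathfrak g(K)$ has only $S$-weights $\ge-2$, then $u\mapsto\vartheta(\langle\xi,\log u\rangle)$ is a character of $U_S(\mathbb A)$. For a smooth function $\varphi$ on $G(K)\backslash G(\mathbb A)$, put
$$\varphi_{S,\xi}(g)=\int_{U_S(K)\backslash U_S(\mathbb A)}\varphi(ug)\,\vartheta(-\langle\xi,\log u\rangle)\,du.$$
The coefficient attached to a nilpotent element $f$ is $\varphi_f=\varphi_{h,f}$, where $(e,h,f)$ is an $\mathfrak{sl}_2$-triple.

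Let $V^+=H_m\perp V$, with $H_m$ split of odd dimension $m$, and let $f$ be regular nilpotent in $\mathfrak{so}(H_m)$. For $\varphi$ on $SO(V^+)$ and $g$ fixed, the function $x\mapsto\varphi_f(xg)$ on $SO(V)(K)\backslash SO(V)(\mathbb A)$ is called a *Bessel coefficient of depth $m$*.

### 1.4. Deforming a grading

The next lemma is a variant of the method of Gomez, Gourevitch and Sahi [GGS1].

Let $(e,h,f)$ be a triple, possibly zero, and $Z$ a grading that commutes with it. Put $S_t=h+tZ$. Let $y\in\mathfrak g(K)$ have $S_1$-weight $-2$ and only $h$-weights $\geq0$, and put $\xi=f+y$. Let $\mathfrak u'$ be a $Z$-stable $K$-subalgebra of the centralizer of the triple, with $Z$-weights $>1$. Put $R_t=\exp(\mathfrak u')U_{S_t}$.

**Lemma.** *For $0\le t\le1$, the element $\xi$ defines a character of $R_t$. If $\varphi_{S_1,\xi}\neq0$, the coefficient of $\varphi$ along $R_t$ for this character is non-zero.*

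Proof. A component of $y$ of $h$-weight $k\ge0$ has $Z$-weight $-2-k$, hence $S_t$-weight $\ge-2$. So $\xi$ is orthogonal to $\mathfrak g_{S_t>2}$. Moreover

(1) $\langle\xi,[x',x]\rangle=0$ for $x'\in\mathfrak u'$ and $x\in\mathfrak u'+\mathfrak g_{S_t\ge1}$.

Indeed $f$ commutes with $x'$. For homogeneous elements, $\langle y,[x',x]\rangle\ne0$ forces $x$ to have $h$-weight $\le0$ and $S_1$-weight $<1$. Such an $x$ lies neither in $\mathfrak u'$ nor in $\mathfrak g_{S_t\ge1}$. This proves (1) and the first assertion.

We let $t$ decrease from $1$. The group $R_t$ changes finitely often. If $t'$ is slightly larger than $t$, then $R_t\subset R_{t'}$, and non-vanishing passes from $t'$ to $t$.

Now let $t>0$ and let $t'$ be slightly smaller than $t$. Put $\mathfrak w=\mathfrak g_{S_t=1}$, and let $\mathfrak w^-$ be its part of negative $Z$-weight. By the above, $\exp\mathfrak w$ normalizes $R_t$ and its character, and $R_{t'}/R_t\simeq\mathfrak w^-$. Fourier expansion gives a non-zero coefficient along $R_{t'}$, for a character that differs from $\xi$ by a rational linear form on $\mathfrak w^-$.

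Conjugation by $\exp w$, for $w\in\mathfrak w(K)$, changes this form by $x\mapsto\langle\xi,[w,x]\rangle$. It suffices to see that all linear forms arise in this way. Let $x\in\mathfrak w^-$ be non-zero, and let $x_0$ be its component of largest $Z$-weight. Its $h$-weight is positive, so $[f,x_0]\ne0$. Since $y$ lowers $Z$-weights, $[f,x_0]$ is a component of $[\xi,x]$. It has $S_t$-weight $-1$, so $[\xi,x]$ is not orthogonal to $\mathfrak w$. $\square$

### 1.5. Separating two Jordan blocks

Let $V^+=H\perp V^-$, where $H=X\oplus X^*$ is hyperbolic of dimension $2\lambda$. Let $u_0$ be regular nilpotent in $\mathfrak{gl}(X)$, and let $f^-\in\mathfrak{so}(V^-)$ be nilpotent of type $\mu$. Denote by $h_0$ and $h^-$ their neutral elements, and put $u=u_0+f^-$. Let $Z_0$ act by $1,-1,0$ on $X,X^*,V^-$.

For $T$ large, $\varphi_{h_0+h^-+TZ_0,\,u}$ is independent of $T$. It is obtained by taking the constant term along the stabilizer of $X$, then the Whittaker coefficient on $GL(X)$ and the coefficient of $f^-$ on $SO(V^-)$. We call it a *mixed coefficient of type $\mu$*.

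**Proposition.** *Let $\mathcal E$ be an irreducible discrete automorphic representation of $SO(V^+)$ with a non-zero mixed coefficient of type $\mu$. Then $\mathcal E$ has a non-zero coefficient of type $(\lambda,\lambda)\cup\mu$. Suppose further that one of the following holds:*

*(a) $\lambda$ is odd and $m=\lambda$;*

*(b) $\lambda$ is even and $m=\lambda-1$;*

*(c) $\lambda$ is even, $\dim V^-$ is odd, $\mu_1<\lambda$ and $m=\lambda+1$.*

*Then there is a decomposition $H=H_m\perp H_{2\lambda-m}$ into split spaces with the following property. Some Bessel coefficient of $\mathcal E$ of depth $m$, viewed on $SO(V)$ with $V=H_{2\lambda-m}\perp V^-$, has a non-zero coefficient of type $(2\lambda-m)\cup\mu$. In cases (a) and (b), the anisotropic line of $H_{2\lambda-m}$ can be prescribed.*

Proof. Lemma 1.4, with $y=0$ and $\mathfrak u'=0$, gives

(1) $\varphi_{h_0+h^-+tZ_0,\,u}\ne0$ for all $t\ge0$.

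The value $t=0$ yields the first assertion.

Given a decomposition of $H$, let $(e_1,h_1,f_1)$ and $(e_2,h_2,f_2)$ be regular triples on the two summands. We shall apply Lemma 1.4 to the first triple, with $Z=h_2+h^-$ and $\mathfrak u'=\mathfrak{so}(V)_{Z>1}$. If the projection of $y$ to $\mathfrak{so}(V)$ is $f_2+f^-$, the conclusion of the lemma at $t=0$ is what we want.

(a) As a module for the triple of $u_0$, the space $H$ is the tensor product of the irreducible module of dimension $\lambda$ with a hyperbolic plane. Any orthogonal basis of the plane gives a decomposition with $u_0=f_1+f_2$ and $h_0=h_1+h_2$. Take $y=f_2+f^-$ and use (1) for $t=0$.

(b) Choose a decomposition with the prescribed line, and regular triples on the summands. The weight $0$ space of $H$ is a hyperbolic plane. So we can choose highest weight vectors $v\in H_{\lambda+1}$ and $w\in H_{\lambda-1}$ such that $f_2^{\lambda/2}v\pm f_1^{\lambda/2-1}w$ are isotropic.

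Identify $\mathfrak{so}(H)$ with $\wedge^2H$. Let $y'$ be the product of $w$ with a lowest weight vector of $H_{\lambda+1}$, normalized by $y'v=w$. Its $h_1$-weight is $\lambda-2$ and its $h_2$-weight is $-\lambda$. Put $u'=f_1+f_2+y'$.

Since $u'^{\lambda/2}v$ is isotropic, $u'^\lambda v=0$. It follows that $u'^{\lambda-1}(f_2v-w)=2f_2^\lambda v\neq0$. The $u'$-chains generated by $v$ and by $f_2v-w$ therefore have length $\lambda$. They span complementary subspaces, which are totally isotropic because their vectors of weight $0$ are isotropic. Their weights are $\lambda,\dots,2-\lambda$ and $\lambda-2,\dots,-\lambda$.

After moving the decomposition by an isometry of $H$, we thus have $u'=u_0$ and $h_1+h_2=h_0+Z_0$. Take $y=f_2+f^-+y'$ and use (1) for $t=1$.

(c) The centralizer in $\mathfrak{so}(H)$ of the triple of $u_0$ is a copy $\mathfrak c$ of $\mathfrak{sl}_2$. The multiplicity of its standard representation in $\mathfrak g_{h_0+h^-=1}$ is the sum of the odd parts of $\mu$, which is odd. In this situation, the raising theorem of Jiang, Liu and Savin [JLS] says that $\mathcal E$ has a non-zero coefficient attached to $u+u_c$, for some non-zero nilpotent $u_c\in\mathfrak c(K)$. The element $u_0+u_c$ has type $(\lambda+1,\lambda-1)$ on $H$. Write it as $f_1+f_2$ and conclude as in (a). $\square$

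## 2. Calculation of exponents

### 2.1. Unramified representations

In 2.1–2.3 we work over $F=K_v$, at a finite place of odd residual characteristic where all the data are unramified. Put $\nu=|\cdot|_v$, and let $\eta$ be the unramified character of order $2$. Define $\mathrm{Re}\,\chi$ by $|\chi|=\nu^{\mathrm{Re}\,\chi}$. Induction and Jacquet functors are normalized. For $\dim V$ even, we do not distinguish a representation from its conjugate under $O(V)$.

An *exponent* is a sequence of characters by which the split torus acts on a subquotient of the Jacquet module along a maximal isotropic flag. The *mean* of a sequence of characters is the mean of their real parts.

A segment is a set $\Delta=\{\chi,\chi\nu,\dots,\chi\nu^{b-1}\}$ of unramified characters, and $\chi$ is its *bottom*. Let $Z(\Delta)$ be the corresponding character of $GL(b,F)$. Put $[b]=\{\nu^{(1-b)/2},\dots,\nu^{(b-1)/2}\}$.

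Let $\rho(b,b')$ be the irreducible spherical representation of a special orthogonal group with Satake parameter $[b]+\eta[b']$. Here $b,b'$ are even if the space has odd dimension, odd if it is non-split of even dimension, and zero otherwise. The inducing character is regular. So, by Macdonald's formula [C], the exponents of $\rho(b,b')$ are the shuffles of the negative halves of $[b]$ and $\eta[b']$, each in increasing order.

To a datum $\mathfrak m=(\Delta_1,\dots,\Delta_k;b,b')$ we attach
$$I(\mathfrak m)=Z(\Delta_1)\times\dots\times Z(\Delta_k)\rtimes\rho(b,b').$$
The segments of $\mathfrak m$ are the non-empty ones among the $\Delta_j$, the $\Delta_j^{-1}$, $[b]$ and $\eta[b']$. Let $\lambda(\mathfrak m)$ be their number. Shorten each of them by one, keeping its centre, and let $\mathfrak m^-$ be the multiset of characters so obtained.

Let $r$ be the Jacquet functor along the stabilizer of an isotropic line. The geometric lemma gives:

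(1) $rI(\mathfrak m)$ is composed of terms $\chi\otimes I(\mathfrak m')$, where $\chi$ is the bottom of a segment $\Delta$ of $\mathfrak m$, and $\mathfrak m'$ is obtained by removing $\chi$ from $\Delta$ and $\chi^{-1}$ from $\Delta^{-1}$.

Let $\pi(\psi_v)$ be the irreducible spherical representation with parameter $\psi_v$. This parameter is the sum of the $\lambda_1$ segments $\chi[b_i]$, where $\chi$ runs through the Satake parameter of $\tau_{i,v}$. We have $|\mathrm{Re}\,\chi|<1/2$ by [JS].

Pair as many of these segments as possible with their inverses. The remaining ones have the form $[b]$ or $\eta[b]$, with $b$ of good parity. A sum $[b]+[b']$ can be rewritten as $\Delta+\Delta^{-1}$ with $\Delta=\{\nu^{(1-b)/2},\dots,\nu^{(b'-1)/2}\}$, and likewise with $\eta$. This changes neither the bottoms nor the shortened multiset. Hence, for orthogonal groups:

(2) $\pi(\psi_v)$ is a subquotient of some $I(\mathfrak m)$ with $\lambda(\mathfrak m)=\lambda_1$ and $\mathfrak m^-=\psi^-_v$, whose bottoms have real part $<1/2$.

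From (1) and (2) we deduce:

(3) in an exponent of $\pi(\psi_v)$, an entry $\chi$ with $\mathrm{Re}\,\chi\ge1/2$ is preceded by an entry $\chi\nu^{-1}$.

Call $v$ *split* if all the $\omega_{i,v}$ are trivial. For such a place, including when $G=Sp(2n)$:

(4) $\pi(\psi_v)$ is a subquotient of $Z(\Delta_1)\times\dots\times Z(\Delta_k)\rtimes\rho_0$, where the $\Delta_j$ are among the $\chi[b_i]$, and $\rho_0$ is spherical with parameter a sum of distinct segments $[b]$ of good parity.

The representation $\rho_0$ is the Aubert dual of a square integrable representation. So every initial part of one of its exponents has negative mean, cf. [Mu]. An initial part of length $l$ of $\chi[b]$ has mean $\mathrm{Re}\,\chi-(b-l)/2$. This is $<1/2$, and it is negative if $l<b$. In particular:

(5) at a split place, the initial parts of the exponents of $\pi(\psi_v)$ have mean $<1/2$.

### 2.2. Bessel modules

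Let $V^+=H_m\perp V$, and let $\pi$ be a smooth representation of $SO(V^+)(F)$. Let $B_m(\pi)$ be its module of coinvariants for the unipotent group and the character that define the Bessel coefficient. It is a representation of $SO(V)(F)$. The following lemma is a local form of the tower property of [GRS].

**Lemma.** *Suppose that $V$ is the sum of a hyperbolic plane and $V'$. There is an exact sequence of representations of $F^\times\times SO(V')(F)$*
$$0\to C_c^\infty(F^\times)\otimes B_{m+2}(\pi)\to rB_m(\pi)\to\nu^{1/2}B_m(r\pi)\to0.$$

Proof. Write $m=2l+1$. Let $x_1,\dots,x_l$ be the weight vectors of $H_m$ of positive weight, in decreasing order, and let $x_{l+1}$ have weight $0$. Let $w\in V$ be isotropic.

For $0\le i\le l$, take the unipotent radical attached to the flag given by $x_1,\dots,x_i,w,x_{i+1},\dots,x_l$. Let $R_i$ be its subgroup of codimension one on which the matrix entry from $x_{i+1}$ to $w$ vanishes. Give $R_i$ the character defined by the entries from $x_{j+1}$ to $x_j$, $1\le j\le l$.

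Up to normalization, $rB_m(\pi)$ is the module of coinvariants for $R_l$. One passes from $R_i$ to $R_{i-1}$ by exchanging the entry from $w$ to $x_i$ with the entry from $x_{i+1}$ to $w$. These are two Lagrangians in a Heisenberg group of dimension $3$. By the Stone–von Neumann theorem, the coinvariants for $R_i$ are those for $R_{i-1}$, with the action of $F^\times=GL(Fw)$ twisted by $\nu^{-1}$.

The group $F^\times\ltimes F$ acts on the coinvariants for $R_0$, the factor $F$ being the entry from $x_1$ to $w$. The trivial character of $F$ gives $B_m(r\pi)$, and a non-trivial character gives $B_{m+2}(\pi)$. The sequence is the Bernstein–Zelevinsky sequence of $F^\times\ltimes F$.

The radicals that define $r$ in the two groups differ in dimension by $m$. So the twist on the quotient is $\nu^{m/2-l}=\nu^{1/2}$. $\square$

### 2.3. The Bessel module of maximal depth

Put $m^*=m-1$ if $\dim V^+$ is odd, and $m^*=m+1$ if it is even. This is the difference between the integers $N$ of $V^+$ and of $V$. Let $J_m(\pi)$ be the Jacquet module of $B_m(\pi)$ along a maximal isotropic flag of $V$. The functor $J_m$ is exact.

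**Proposition.** *(i) If $\lambda(\mathfrak m)<m^*$, then $J_m(I(\mathfrak m))=0$.*

*(ii) If $\lambda(\mathfrak m)=m^*$, then $J_m(I(\mathfrak m))$ has a finite filtration on whose quotients the split torus acts by unramified characters. Each of these has Satake parameter $\mathfrak m^-$.*

*(iii) Let $\Psi$ be a parameter of $SO(V^+)$ with $\lambda_1=m^*$, and let $v$ be split. The initial parts of the exponents of $B_m(\pi(\Psi_v))$ have mean $<1/2$.*

Proof. We prove (i) and (ii) together by induction on the Witt index of $V$, assuming $\lambda(\mathfrak m)\le m^*$. The integer $N$ is that of $V^+$.

Suppose $\dim V\le1$. Then $B_m$ is a Whittaker module and $m^*=N$. If $I(\mathfrak m)$ is generic, all the segments have length $1$. So $\lambda(\mathfrak m)=m^*$ and $\mathfrak m^-$ is empty.

Suppose that $V$ is an anisotropic plane. Then $\dim V^+=2n+1$, $m=2n-1$ and $m^*=N-2$. We claim that $B_m$ kills every representation induced from a character of $GL(2)\times GL(1)^{n-2}$.

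If not, then by [MW1] the regular nilpotent element of $\mathfrak{so}(H_m)$ lies in the nilradical of an $F$-parabolic subalgebra with this Levi factor. The corresponding self-dual flag has $2n-1$ steps. The Jordan chain of length $2n-1$ must meet every step, so its middle vector generates the middle quotient, which is the anisotropic line of $V^+$. Then $H_m$ and $V^+$ have the same anisotropic kernel, and $V$ is hyperbolic. This contradiction proves the claim.

Hence $B_m(I(\mathfrak m))\neq0$ forces all the $\Delta_j$ to have length $1$, and $b,b'\le2$. The inequality $\lambda(\mathfrak m)\le N-2$ then gives $b=b'=2$ and is an equality. Also $\mathfrak m^-=\{1,\eta\}$, which is the Satake parameter of $SO(V)$.

Now let $V$ be isotropic. By induction $J_{m+2}(I(\mathfrak m))=0$. So Lemma 2.2 gives
$$(1)\qquad J_m(\pi)\simeq\nu^{1/2}J_m(r\pi)$$
for every $\pi$ whose constituents occur in $I(\mathfrak m)$. Apply 2.1(1). The terms in which a segment has disappeared contribute nothing, by induction. For the others, $\mathfrak m^-=\mathfrak m'^-+\{\chi\nu^{1/2},\chi^{-1}\nu^{-1/2}\}$. This proves (i) and (ii).

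For (iii), apply (1) repeatedly to the representation of 2.1(4). An iterated Jacquet module of it is composed of terms
$$(\chi_1,\dots,\chi_t)\otimes Z(\Delta'_1)\times\dots\times Z(\Delta'_k)\rtimes\rho'.$$
Here $(\chi_1,\dots,\chi_t)$ is a shuffle of initial parts of the $\Delta_j^{\pm1}$ and of an exponent of $\rho_0$. Apply 2.1(1) and 2.1(2) to $\rho_0$. They show that the constituents of the second factor occur in representations $I(\mathfrak m')$ with $\lambda(\mathfrak m')\le m^*$. The inequality is strict if some $\Delta'_j$ is empty.

By (i), only proper initial parts of the $\Delta_j^{\pm1}$ contribute. So $(\chi_1,\dots,\chi_t)$ has negative mean, and (1) adds $1/2$ to it. $\square$

### 2.4. Functions with prescribed Satake parameters

We return to the global situation. Let $\psi$ be a parameter of $G$. Say that a function on $G(K)\backslash G(\mathbb A)$ *belongs to* $\psi$ if, for almost all $v$, it is spherical and generates a finite-dimensional module over the spherical Hecke algebra, all of whose characters have parameter $\psi_v$.

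**Lemma.** *Let $\varphi$ be smooth, of uniform moderate growth, and finite under a maximal compact subgroup. If $\varphi$ belongs to $\psi$, it is an automorphic form.*

Proof. Let $P$ be a standard parabolic subgroup with Levi factor $M$. Write $M(\mathbb A)=M(\mathbb A)^1\times A$, with $A\simeq\mathbb R^k$. Project the constant term $\varphi_P$ on a cuspidal representation $\kappa$ of $M(\mathbb A)^1$. The result is a continuous function $\Phi$ on $A$, with values in a finite-dimensional space.

The spherical Hecke algebra of $M(K_v)$ is finite over that of $G(K_v)$. Its elements coming from the split centre act on $\Phi$, up to scalars, by the translations of a lattice $(\log q_v)\Lambda$, with $\Lambda$ fixed. Two places of different residual characteristics give a dense group of translations. So $\Phi$ is an exponential polynomial, of degree bounded independently of $\kappa$.

If $x$ is one of its exponents, the twist $\kappa_x$ has Satake parameters $\psi_v$. By 1.2(1) and the uniqueness of isobaric decompositions [JS], there are finitely many possibilities for the linear factors of $\kappa_x$ and for the parameter of its classical factor. By 1.2(2), there are finitely many possibilities for its infinitesimal character.

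So an ideal of finite codimension in the centre of the enveloping algebra kills all the cuspidal components of $\varphi$. It kills $\varphi$, by [MW3] I.3.4. $\square$

### 2.5. A criterion for square integrability

Consider a cuspidal representation occurring in the constant term of an automorphic form along the stabilizer of an isotropic flag. We call the sequence of its linear factors, with the unitary normalization, an *exponent* of the form. In taking means, a factor $\tau|\cdot|^x$ of $GL(a)$ with $\tau$ unitary counts as $a$ entries of real part $x$.

The form is square integrable if and only if all initial parts of its exponents have negative mean ([MW3] I.4.11). At an unramified place, Frobenius reciprocity turns an exponent of the form into an exponent of the local representation that it generates. Each factor is replaced by its Satake parameter, in some order.

**Lemma.** *Let $\varphi$ be an automorphic form that belongs to $\psi$ and is not square integrable. Then some exponent of $\varphi$ begins with*
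$$\tau|\cdot|^{x},\ \tau|\cdot|^{x+1},\dots,\ \tau|\cdot|^{y},$$
*where $\tau$ is one of the $\tau_i$ and $x+y\ge1$.*

Proof. We use the argument of the Langlands classification. Write the real part of each cuspidal exponent as $z-\sum_{\alpha\in I}c_\alpha\alpha$. Here $I$ is a set of simple relative roots, the $c_\alpha$ are positive, and $z$ is dominant and orthogonal to $I$. Choose an exponent for which the norm of $z$ is largest. Among these, choose one for which the Levi subgroup $M$ defined by $I$ is minimal.

Take the part of the constant term along $M$ whose central exponent has real part $z$. By the choice of $z$, its exponents relative to $M$ are weakly negative. By the choice of $M$, they are strictly negative. We obtain a representation of $M$ that is discrete modulo the centre, and $M\ne G$ by hypothesis.

Its linear factors are twists of Speh representations [MW2]. By 1.2(1) and [JS], they are built from representations $\tau_i|\cdot|^x$ with $x\in\frac12\mathbb Z$. If $z=0$, each of them contributes the same pair twice to $\psi$, which is excluded. So the first coordinate of $z$ is positive. It equals $(x+y)/2$ for the first linear factor, and $x+y$ is an integer. $\square$

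### 2.6. Descent

**Proposition.** *Let $V^+=H_m\perp V$, with $SO(V^+)$ and $SO(V)$ quasi-split. Let $\Psi$ be a parameter of $SO(V^+)$ with $\lambda_1=m^*$, and let $\mathcal E\subset L^2_\Psi$ be irreducible. Suppose that a Bessel coefficient of $\mathcal E$ of depth $m$ has a non-zero coefficient of type $\mu$. Then $\Psi^-$ is a parameter of $SO(V)$, and some constituent of $L^2_{\Psi^-}$ has a non-zero coefficient of type $\mu$.*

Proof. The Bessel coefficient has uniform moderate growth. One of its isotypic components $\varphi$ under a maximal compact subgroup still has a non-zero coefficient of type $\mu$. For almost all $v$, the function $\varphi$ is the image of a spherical vector under an equivariant map defined on $B_m(\pi(\Psi_v))$.

Spherical vectors inject into the minimal Jacquet module, compatibly with the Satake isomorphism. By 2.1(2) and Proposition 2.3(ii), the Hecke algebra acts on $\varphi$ through a finite-dimensional quotient with parameter $\Psi^-_v$. In particular $\Psi_v^-$ has the determinant required by $V$, for almost all $v$. So $\Psi^-$ is a parameter of $SO(V)$ and $\varphi$ belongs to it.

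By Lemma 2.4, $\varphi$ is an automorphic form. If it were not square integrable, Lemma 2.5 would give an initial part of mean $\ge1/2$. At a split place this contradicts Proposition 2.3(iii). So $\varphi$ is a finite sum of vectors in constituents of $L^2_{\Psi^-}$. $\square$

### 2.7. Polar parts of Eisenstein series

Let $\psi$ be a parameter of $SO(V)$ and let $\sigma\subset L^2_\psi$ be irreducible. Let $(\tau,c)$ be a pair of the type of the dual group, with $\tau$ on $GL(a)$. Assume that $(\tau,c)$ occurs in $\psi$ or $c=0$, and that $(\tau,c+2)$ does not occur in $\psi$. Let $\psi'$ be obtained by replacing $(\tau,c)$ with $(\tau,c+2)$, and put $z=(c+1)/2$.

Let $E(s)$ be an Eisenstein series attached to a holomorphic section of the representation induced from $\tau|\cdot|^s\otimes\sigma$.

**Lemma.** *The coefficients of the negative powers of $s-z$ in the Laurent expansion of $E(s)$ lie in $L^2_{\psi'}$.*

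Proof. Such a coefficient $\varphi$ is an automorphic form belonging to $\psi'$. By the formula for constant terms ([BL] §6), its exponents are obtained by inserting $\tau|\cdot|^{z}$ or $\tau|\cdot|^{-z}$ into an exponent of $\sigma$. The insertion of $\tau|\cdot|^z$ in the first position does not occur, since it comes from the section itself, which is holomorphic.

Suppose that $\varphi$ is not square integrable, and take the initial part given by Lemma 2.5. The initial parts of the exponents of $\sigma$ have negative mean. So our initial part contains the inserted entry, and this entry is $\tau|\cdot|^z$. Removing it leaves a non-empty initial part of an exponent of $\sigma$.

If $y=z$, this part has mean $(x+y-1)/2\ge0$, which is impossible.

If $y>z$, it contains $\tau|\cdot|^{z+1}$ and not $\tau|\cdot|^z$. Let $\chi$ occur in the Satake parameter of $\tau_v$. By 2.1(3), $\chi\nu^z=\chi'\nu^{z+k}$ for some $\chi'$ in that parameter and some integer $k\ne0$. This contradicts $|\mathrm{Re}\,\chi|,|\mathrm{Re}\,\chi'|<1/2$. $\square$

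### 2.8. A non-zero residue

Let $\psi_0=(\tau_1,c_1)\boxplus\dots\boxplus(\tau_r,c_r)\boxplus\theta$ be a parameter of a quasi-split group $SO(V^-)$. We allow $c_i=0$, but the $(\tau_i,c_i)$ must be distinct and of the type of the dual group. The term $\theta$ is either empty, or a pair $(\chi,1)$ with $\chi$ a character. In the second case we assume
$$L(1/2,\tau_i\otimes\chi)\neq0\quad\text{whenever }c_i=0.$$
Put $\lambda=\sum a_i$ and $\Psi=(\tau_1,c_1+2)\boxplus\dots\boxplus(\tau_r,c_r+2)\boxplus\theta$. Define $V^+$ as in 1.5.

**Proposition.** *If a constituent $\sigma$ of $L^2_{\psi_0}$ has a non-zero coefficient of type $\mu$, then a constituent of $L^2_\Psi$ has a non-zero mixed coefficient of type $\mu$.*

Proof. Order the indices so that $c_1\ge\dots\ge c_r$, and put $z_i=(c_i+1)/2$. Consider the Eisenstein series $E(F,s)$ attached to a section $F$ of the representation induced from
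$$\tau_r|\cdot|^{s_r}\otimes\dots\otimes\tau_1|\cdot|^{s_1}\otimes\sigma .$$
Let $\mathrm{Res}$ be the operation of taking the residue at $s_1=z_1$, then at $s_2=z_2$, and so on.

By induction in stages and Lemma 2.7, the first residue is an Eisenstein series attached to a discrete representation in which $c_1$ has been raised by $2$. Because of our ordering, the hypotheses of that lemma hold again at each later step. So $\mathrm{Res}\,E(F,s)\in L^2_\Psi$. It remains to choose $F$ so that its mixed coefficient is non-zero.

Let $Q=M_QU_Q$ be the stabilizer of $X$, and let $Qw_0U_Q$ be the open double coset. Let $\Sigma$ be a large finite set of places, outside which $F$ is spherical. Take $F$ supported in $Qw_0U_Q$ at one finite place of $\Sigma$. Then only this double coset contributes to the value at $1$ of the mixed coefficient of $E(F,s)$.

This value is therefore obtained by applying three operations: the intertwining operator of $w_0$, the Whittaker coefficient of an Eisenstein series of $GL(\lambda)$, and a non-zero coefficient of $\sigma$ of type $\mu$. By the formulas of Gindikin–Karpelevich and Casselman–Shalika ([Sh]), it equals
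$$C(s)\,\ell(F_\Sigma,s).$$
Here $\ell$ is built from the intertwining integrals and the Jacquet integrals at the places of $\Sigma$, and from the coefficient of $\sigma$. All $L$-functions below are partial $L$-functions outside $\Sigma$, and
$$C(s)=\prod_i\frac{L(s_i,\tau_i\times\sigma)\,L(2s_i,\tau_i,R)}{L(1+s_i,\tau_i\times\sigma)\,L(1+2s_i,\tau_i,R)}\ \prod_{i<j}\frac{L_{ij}(s_i+s_j)}{L_{ij}(1+s_i+s_j)\,L_{ij}(1+s_j-s_i)}.$$
We have written $L_{ij}(s)=L(s,\tau_i\times\tau_j)$. The representation $R$ is $\mathrm{Sym}^2$ if $\dim V^-$ is odd and $\wedge^2$ if it is even.

The shape of $\psi_0$ gives
$$\frac{L(s,\tau_i\times\sigma)}{L(1+s,\tau_i\times\sigma)}=\frac{L(s,\tau_i\times\theta)}{L(1+s,\tau_i\times\theta)}\prod_j\frac{L_{ij}(1+s-z_j)}{L_{ij}(s+z_j)}.$$
Hence $C=\prod_iA_i\prod_{i<j}A_{ij}$, where
$$A_i=\frac{L_{ii}(1+s_i-z_i)\,L(2s_i,\tau_i,R)\,L(s_i,\tau_i\times\theta)}{L_{ii}(s_i+z_i)\,L(1+2s_i,\tau_i,R)\,L(1+s_i,\tau_i\times\theta)},$$
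$$A_{ij}=\frac{L_{ij}(1+s_j-z_i)}{L_{ij}(1+s_j-s_i)}\cdot\frac{L_{ij}(s_i+s_j)}{L_{ij}(s_j+z_i)}\cdot\frac{L_{ij}(1+s_i-z_j)}{L_{ij}(s_i+z_j)\,L_{ij}(1+s_i+s_j)}.$$

The first quotient in $A_{ij}$ is the one whose arguments can be $\le1/2$ at $z$. But the residue in $s_i$ is taken before the residue in $s_j$, and on the hyperplane $s_i=z_i$ the first two quotients are identically $1$. In the third quotient the arguments at $z$ are real and $\ge1$. One of them equals $1$ only if $z_i=z_j$, and then $\tau_i\ne\tau_j$. By [JS] and [Sh], this quotient is holomorphic and non-zero at $z$.

Next, $A_i$ has a simple pole at $z_i$.

- If $c_i>0$, the pole comes from $L_{ii}(1+s_i-z_i)$. The other factors are holomorphic and non-zero, because $(\tau_i,c_i)\neq\theta$.
- If $c_i=0$, the two factors $L_{ii}$ cancel. The pole comes from $L(2s_i,\tau_i,R)$, by the condition on the type. The factor $L(1/2,\tau_i\times\theta)$ is non-zero by hypothesis, since the omitted local factors are finite at $1/2$.

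It follows that $\mathrm{Res}\,C\neq0$.

At every place of $\Sigma$, take a smooth section of the form $w_0u\mapsto\phi(u)\,\xi(s)$, with $\phi\in C_c^\infty(U_Q(K_v))$ of integral $1$. The intertwining integral then returns the vector $\xi(s)$. The Jacquet integrals are entire and nowhere identically zero. So we can make $\ell(F_\Sigma,s)$ holomorphic and non-zero at $z$, and then $\mathrm{Res}(C\ell)\neq0$.

The local integrals are meromorphic families of continuous operators on smooth vectors [Wa]. So $\mathrm{Res}(C\ell)$ depends continuously on a finite jet of the section at $z$. We may therefore replace the section by one that is polynomial in $s$ and finite under a maximal compact subgroup, keeping the support condition at our finite place. $\square$

## 3. Wave fronts

### 3.1. The upper bound

**Lemma.** *The non-zero coefficients of a constituent of $L^2_\psi$ have type $\le d(p(\psi))$.*

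Proof. Choose a split place $v$ of large residual characteristic at which the constituent is spherical, and use 2.1(4). Let $p_0$ be the partition formed by the lengths of the segments of $\rho_0$. The geometric wave front set of $\rho_0$ is $d(p_0)$. This is a case of the main theorem of [W] for odd orthogonal groups, and it is proved in [O] for all split groups.

Duality exchanges the inclusion of Levi subgroups with the induction of orbits, cf. [BV] Appendix and [W] 1.8. So the induced representation of 2.1(4) has geometric wave front set $d(p(\psi))$. A non-zero Fourier coefficient gives a non-zero degenerate Whittaker module at $v$. By [MW1], its orbit lies in the closure of the wave front set. $\square$

### 3.2. Proof of (i) for orthogonal groups

By 3.1, it is enough to prove the following statement.

**Theorem.** *Let $\psi$ be a parameter of a quasi-split group $SO(V)$ that satisfies (H). Then a constituent of $L^2_\psi$ has a non-zero coefficient of type $d(p(\psi))$.*

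Proof. We argue by induction on $\dim V$, the case $\dim V\le1$ being trivial. A quasi-split special orthogonal group is determined by its dimension and, in even dimension, by its discriminant. So we may replace $V$ by any quasi-split space with these invariants.

Put $\lambda=\lambda_1$. In each of four cases we define a parameter $\psi_0$ of a quasi-split group $SO(V^-)$ with $\dim V^-<\dim V$. The critical indices of $\psi_0$ come from those of $\psi$, so $\psi_0$ satisfies (H). By induction and Proposition 2.8, we get a representation $\mathcal E\subset L^2_\Psi$ with a non-zero mixed coefficient of type $\mu=d(p(\psi_0))$.

*Case 1: $\dim V$ is odd and $\lambda$ is even.* Take $\psi_0=\psi^-$, which is orthogonal. We have $\dim V^-=\dim V-\lambda-1$ and $\Psi=\psi^+$. By 1.1(1), $d(p(\psi))=(\lambda+1)\cup\mu$.

Apply Proposition 1.5(b), choosing the line so that $H_{\lambda+1}\perp V^-$ is split. For $m=\lambda-1$ we have $m^*=\lambda$. Proposition 2.6 applies, and $\Psi^-=\psi$.

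*Case 2: $\dim V$ is odd and $\lambda$ is odd.* The indices with $b_i=1$ are critical. By (H), choose $\chi$ different from all the $\tau_i$ such that $L(1/2,\tau_i\otimes\chi)\ne0$ for these indices. Take $\psi_0=\psi^-\boxplus(\chi,1)$ and $\theta=(\chi,1)$. We have $\dim V^-=\dim V-\lambda$ and $\Psi=\psi^+\boxplus(\chi,1)$. The transpose of $p(\psi_0)$ is $(\lambda_2+1,\lambda_3,\dots)$. By 1.1(3), $d(p(\psi))=(\lambda)\cup\mu$.

Apply Proposition 1.5(a), choosing the line so that $H_\lambda\perp V^-$ is split. For $m=\lambda$ we have $m^*=\lambda+1$, which is the number $\lambda_1$ of $\Psi$. Proposition 2.6 applies, and again $\Psi^-=\psi$.

In the two remaining cases $\dim V$ is even. Then $\lambda$ is even, since $a_i$ is even whenever $b_i$ is.

*Case 3: $\dim V$ is even and $\lambda_2<\lambda$.* Take $\psi_0=\psi^-$, which is symplectic. We have $\dim V^-=\dim V-\lambda+1$ and $\Psi=\psi^+$. By 1.1(3), $d(p(\psi))=(\lambda-1)\cup\mu$ and $\mu_1<\lambda$.

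Apply Proposition 1.5(c). The space $H_{\lambda-1}\perp V^-$ is a sum of two split spaces of odd dimension, so it is quasi-split. For $m=\lambda+1$ we have $m^*=\lambda$. Proposition 2.6 gives the required representation. It also shows that this space has the discriminant of $V$.

*Case 4: $\dim V$ is even and $\lambda_2=\lambda$.* All the $b_i$ are at least $2$. Take $\psi_0=(\psi^-)^-$. We have $\dim V^-=\dim V-2\lambda$ and $\Psi=\psi$. By 1.1(2), $d(p(\psi))=(\lambda,\lambda)\cup\mu$. The first assertion of Proposition 1.5 shows that $\mathcal E$ itself has the required coefficient. $\square$

**Remark.** The proof uses only one character $\chi$ for each critical value of $b$, outside an explicit finite set.

### 3.3. Proof of (i) for symplectic groups

Let $\psi$ be a parameter of $Sp(2n)$ that satisfies (H), and put $p=p(\psi)$. If $\psi=(1,2n+1)$, the trivial representation has the required wave front. Otherwise all the $b_i$ are at most $2n-1$. Also $(1,2n-1)$ does not occur in $\psi$, since an orthogonal parameter of dimension $2$ has non-trivial determinant. So
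$$\Psi=\psi\boxplus(1,2n-1)$$
is a parameter of the split group $SO(V)$ with $\dim V=4n$. It has the same critical indices as $\psi$. By 3.2 there is a representation $\Pi\subset L^2_\Psi$ with wave front $q=d(p(\Psi))$. We descend $\Pi$ along the Siegel parabolic subgroup, as in the theory of automorphic forms of low rank [Li].

*The partition $q$.* The transpose of $p(\Psi)$ is $(\lambda_1+1,\dots,\lambda_{2n-1}+1)$. The partition $d(p)+(1^{2n})$ is orthogonal and lies below this transpose, so it lies below $q$. Hence $q$ has $2n-1$ or $2n$ parts. An orthogonal partition of an even number has an even number of parts. Thus
$$q=\mu+(1^{2n}),\qquad \mu\ge d(p).$$

*A normal form.* Let $\xi\in\mathfrak{so}(V)$ have type $q$ and define a non-zero coefficient of $\Pi$. Write $(\ ,\ )$ for the form on $V$. The space $W=V/\ker\xi$ has dimension $2n$ and carries the symplectic form $\omega(x,x')=(\xi x,x')$. The element $\xi$ induces a nilpotent element $Y\in\mathfrak{sp}(W)$ of type $\mu$. If $T:V\to W$ is the projection and $T^*$ its adjoint, then $T^*T=\xi$ and $TT^*=Y$.

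Give $W\oplus W$ the split form $((a,b),(a',b'))=\omega(b,a')-\omega(a,b')$. The map $T_0(a,b)=a+\frac12Yb$ has adjoint $T_0^*w=(\frac12Yw,w)$, so $T_0T_0^*=Y$. The injections $T^*$ and $T_0^*$ therefore induce the same form on $W$. By Witt's theorem, we may identify $V$ with $W\oplus W$ so that $T=T_0$. Then $\xi=f+y$, where
$$f(a,b)=(0,a),\qquad y(a,b)=(\tfrac12Ya+\tfrac14Y^2b,\ \tfrac12Yb).$$

The element $f$ has neutral element $h=\mathrm{diag}(1,-1)$. Its triple commutes with the diagonal subgroup $Sp(W)$, and $U_h$ is the unipotent radical of a Siegel parabolic subgroup. Let $Z\in\mathfrak{sp}(W)$ be a neutral element for $Y$. Then $y$ has $h$-weights $0$ and $2$, and $\xi$ has $(h+Z)$-weight $-2$.

*Non-vanishing.* We use the following theorem of [GGS2] §8 and [GGKPS]. Suppose that $\xi$ defines a non-zero coefficient of $\Pi$, and that no element of larger type does. Then, for every grading $S$ with $[S,\xi]=-2\xi$, there is $\varphi\in\Pi$ with $\varphi_{S,\xi}\neq0$.

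Take $S=h+Z$, and apply Lemma 1.4 with $\mathfrak u'=\mathfrak{sp}(W)_{Z>1}$. We obtain a function $x\mapsto\varphi_f(xg)$ on $Sp(W)(K)\backslash Sp(W)(\mathbb A)$ whose coefficient attached to $Y/2$ is non-zero. As in 2.6, replace it by an isotypic component $\varphi'$.

*The parameter of $\varphi'$.* For almost all $v$, the representation $\Pi_v$ is the unramified theta lift of $\pi(\psi_v)$, cf. [MVW]. In the Schrödinger model attached to our Siegel subgroup, the coinvariants of the Weil representation for $(U_h,f)$ form the regular representation $C_c^\infty(Sp(W)(K_v))$. So the coinvariants of $\Pi_v$ are a quotient of the contragredient of $\pi(\psi_v)$, which has the same Satake parameter.

Thus $\varphi'$ generates $\pi(\psi_v)$ at $v$. By Lemma 2.4 it is an automorphic form. By Lemma 2.5 and 2.1(5) it is square integrable. So a constituent of $L^2_\psi$ has a non-zero coefficient of type $\mu\ge d(p)$. By 3.1, $\mu=d(p)$, and this constituent has wave front $d(p)$. $\square$

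### 3.4. Proof of (ii)

We recall the multiplicity formula of [Ar], Theorem 1.5.2. If $\tau_i$ is symplectic, let $x_i$ be the element of the centralizer of $\psi$ that acts by $-1$ on the $i$-th summand and by $1$ on the others. Every constituent $\pi$ of $L^2_\psi$ satisfies
$$(1)\qquad\prod_v\langle x_i,\pi_v\rangle=\prod_{j\ne i}\varepsilon(1/2,\tau_i\times\tau_j)^{\min(b_i,b_j)},$$
cf. [CL] §8.3. The root number is $1$ when $\tau_j$ is also symplectic. The local pairing is trivial on the identity component of the local centralizer.

Let $K=\mathbb Q$ and let $p$ be non-special. To the parts of good parity, attach distinct characters of order at most $2$, chosen so that the determinant condition holds. Repeating a character is allowed for parts of different sizes. The parts of bad parity come in equal pairs. To these pairs, attach distinct representations generated by odd Maass cusp forms for $SL(2,\mathbb Z)$. This defines a parameter $\psi$ with $p(\psi)=p$, and it has a critical index $i$.

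At every place, $\tau_i$ is a principal series induced from characters $(\chi_v,\chi_v^{-1})$. So $x_i$ lies in the identity component of every local centralizer, and the left side of (1) is $1$. For the same reason, $\varepsilon(1/2,\tau_i\otimes\chi)=\prod_v\chi_v(-1)=-1$ for every character $\chi$ of order at most $2$.

If $b_i$ is odd, the right side of (1) is $-1$ raised to the number of even parts larger than $b_i$. If $b_i$ is even, it is $-1$ raised to the number of odd parts smaller than $b_i$. In both cases this number is congruent to $N-\lambda_{b_i}$ modulo $2$, so it is odd. Thus (1) cannot hold, and $L^2_\psi=0$. $\square$

### 3.5. Proof of (iii)

Choose two holomorphic newforms of level $2$, with the same Atkin–Lehner eigenvalue and with weights $k_1,k_2\ge4$ such that $k_1\not\equiv k_2 \pmod 4$. They exist because both eigenvalues occur in all large even weights. Let $\tau_1,\tau_2$ be the associated representations. They have the same component at $2$, an unramified twist of the Steinberg representation, and $\varepsilon(1/2,\tau_1)\varepsilon(1/2,\tau_2)=-1$. Take
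$$\psi=(\tau_1,1)\boxplus(\tau_2,1)\boxplus(1,2)$$
for the split group $SO(7)$. Then $p(\psi)=(2,2-1,1,1,1)=(2,1^4)$ and $d(p(\psi))=(5,1,1)$.

Modulo the centre, the centralizer of $\psi$ is generated by $x_1$ and $s_\psi=x_1x_2$. The multiplicity formula says that a member $\pi$ of the global packet occurs in $L^2_\psi$ if and only if
$$(1)\qquad\prod_v\langle s_\psi,\pi_v\rangle=-1,\qquad\prod_v\langle x_1,\pi_v\rangle=\varepsilon(1/2,\tau_1).$$
At every finite place, $s_\psi$ lies in the identity component of the local centralizer. At the place $2$, this is because $\tau_1$ and $\tau_2$ have the same component there. So the first condition reads $\langle s_\psi,\pi_\infty\rangle=-1$.

By [AMR], the packet at infinity is the Adams–Johnson packet [AJ] of $SO(4,3)$ with Levi subgroups of type $SO(2)\times SO(2)\times SO(3)$. It consists of three modules $A_{\mathfrak q}(\Lambda)$.

- For two of them, the last factor of the Levi subgroup is $SO(2,1)$. They form the associated $L$-packet and have $\langle s_\psi,\cdot\rangle=1$.
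- For the third, denoted $\pi_0$, the last factor is compact. It has the opposite sign in the stable character, so $\langle s_\psi,\pi_0\rangle=-1$.

Thus the first condition of (1) is equivalent to $\pi_\infty=\pi_0$. At the place $2$, the associated $L$-packet is contained in the Arthur packet, by [Ar] Proposition 7.4.1. It has two members, which take opposite values on $x_1$. So the second condition can be met as well, and $L^2_\psi\neq0$.

Let $V_+$ and $V_-$ be the complexifications of the definite parts of the quadratic space, of dimensions $4$ and $3$. The parabolic subalgebra $\mathfrak q=\mathfrak l+\mathfrak u$ defining $\pi_0$ is the stabilizer of a flag $X_1\subset X_2$, where $X_2$ is an isotropic plane in $V_+$. The associated variety of the annihilator of $\pi_0$ is the closure of the set of conjugates of $\mathfrak u\cap\mathfrak p=X_2\wedge V_-$.

An element of $X_2\wedge V_-$ sends $V_+$ into $V_-$, sends $V_-$ into $X_2$, and kills $X_2$. Its cube is zero. By Matumoto's theorem [Ma], a nilpotent element that defines a non-zero Fourier coefficient of $\pi$ lies in the associated variety of the annihilator of $\pi_\infty$. So the types of the non-zero coefficients have all their parts $\le3$, and none of them is $(5,1,1)$. $\square$

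## Index of notation

$B_m$ 2.2; $d$ 1.1; $H_m$ 1.3; $I(\mathfrak m)$ 2.1; $J_m$ 2.3; $L^2_\psi$ 1.2; $\lambda_k$ Introduction; $\lambda(\mathfrak m)$, $\mathfrak m^-$ 2.1; $m^*$ 2.3; $p(\psi)$ Introduction; $\pi(\psi_v)$ 2.1; $\psi^\pm$ Introduction; $\psi_v$ 1.2; $q_O$ 1.1; $r$ 2.1; $\rho(b,b')$ 2.1; $U_S$, $\varphi_{S,\xi}$, $\varphi_f$ 1.3; $Z(\Delta)$ 2.1.
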